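# Wellordered families of Suslin sets: a proof of Sargsyan's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Assume ZF + AD + DC. We prove that if $\kappa$ is a Suslin cardinal of uncountable cofinality, then there is no $\kappa^+$-sequence of distinct $\kappa$-Suslin sets. For regular $\kappa$ this was conjectured by Sargsyan. The same method proves two conjectures of Levinson. We replace direct limits of mice by germs of local rank functions. The proofs use no inner model theory.

## 1. Introduction

We work in ZF + AD + DC. All pointclasses are boldface. For a pointclass $\Gamma$, let $h(\Gamma)$ be the least ordinal that does not inject into $\Gamma$. It is a cardinal, called the least *$\Gamma$-unreachable* cardinal. Let $S(\kappa)$ be the class of $\kappa$-Suslin sets. An infinite cardinal $\kappa$ is a *Suslin cardinal* if $S(\kappa)\ne\bigcup_{\gamma<\kappa}S(\gamma)$.

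### Previous results

- Harrington [Ha] proved $h(\Pi^0_\beta)=\omega_1$ for $0<\beta<\omega_1$.
- Kechris [Ke] conjectured $h(\Sigma^1_{2n+2})=\delta^1_{2n+2}$. Jackson [J90] proved this for $\Delta^1_{2n+2}$. Work of Jackson and Martin excludes strictly *monotone* $\kappa^+$-sequences in $S(\kappa)$ for uncountable regular Suslin $\kappa$; see [J90, LNS].
- Hjorth [Hj] proved Kechris's conjecture for $n=0$, and Sargsyan [Sa] proved it for all $n$.
- Sargsyan [Sa] conjectured that $\mathrm{AD}^+$ implies $h(S(\kappa))=\kappa^+$ for every (uncountable) regular Suslin cardinal $\kappa$. Levinson, Neeman and Sargsyan [LNS] proved this when $V=L(\mathbb R)$ and $S(\kappa)$ is inductive-like.
- Levinson [Le] obtained bounds for the levels of the envelope of $\Pi^1_{2n+2}$. He made two conjectures. The first is that Harrington's theorem lifts to $\Delta^1_3$; he notes that the higher odd levels are also open. The second is that every cardinal of uncountable cofinality between $\delta^1_4$ and $\delta^1_6$ has the form $h(\Gamma)$.

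The proofs in [Hj, Sa, LNS, Le] all use directed systems of mice.

### New results

Write $W(B)$ for the pointclass of continuous preimages of $B$.

**Theorem A.** *For every Suslin cardinal $\kappa$,*
$$h(S(\kappa))=\begin{cases}\kappa^+&\text{if }\operatorname{cf}\kappa>\omega,\\ \kappa^{++}&\text{if }\operatorname{cf}\kappa=\omega.\end{cases}$$
*If $\operatorname{cf}\kappa>\omega$, then also $h(W(B))\le\kappa^+$ for every $B$ in the $\sigma$-algebra generated by $S(\kappa)$. If $\kappa$ is uncountable and regular, this bound holds for every $B$ with an $\infty$-Borel code on $\kappa$.*

This proves Sargsyan's conjecture and extends it to singular cardinals. Section 5.5 shows that the conjecture needs only $\mathrm{DC}_{\mathbb R}$, which is part of $\mathrm{AD}^+$.

**Theorem B.** *Let $\Gamma$ be $\Pi^1_1$-like (see §2). Then $h(W(B))\le\delta(\Gamma)$ for every $B\in\Gamma\cap\check\Gamma$. Hence $h(\Gamma')\le\delta(\Gamma)$ for every pointclass $\Gamma'\subsetneq\Gamma\cap\check\Gamma$.*

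Taking $\Gamma=\Pi^1_{2n+1}$ gives Levinson's first conjecture at every odd level. No scales are assumed. (The recent preprint [CMSS] develops Gandy–Harrington forcing for $\Sigma^1_3$. I have not seen its full text, and it may overlap with the case $\Gamma=\Pi^1_3$.)

**Theorem C.** *Every cardinal $\lambda$ with $\delta^1_4\le\lambda\le\delta^1_6$ and $\operatorname{cf}\lambda>\omega$ equals $h(\Gamma)$ for some pointclass $\Gamma$.*

This is Levinson's second conjecture.

### Method

Zhu [Zh, §4] handles the ordinals of the direct limit $M_{1,\infty}$ through ranks of wellfounded relations with countable ordinal parameters. Each local rank is simply definable and subject to boundedness. Its germ, that is, its value at the uniform indiscernibles, names a large ordinal invariantly. Such ordinals can then be used as parameters in integer games.

We use a similar device to remove the direct limits from the unreachability problem. Our local ranks are the ranks of the restrictions of a tree to ordinals $\xi<\kappa$, and germs are taken modulo a measure on $\kappa$.

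The additional ingredient is a self-referential game. Player II must produce a code for the set indexed by the outcome. Player I offers a real $u$ and two candidate outcomes. Which candidate counts at stage $\xi$ depends on whether $u$ appears, at that stage, to belong to II's set.

The underlying supremum game is due to Solovay and Martin. Letting II play an extra witness is as in the almost everywhere uniformization arguments of Chan and Jackson; see [Ch]. The switch between candidates resembles the proof of Rice's theorem. Lemma 5.5 is a version of the Kunen tree; compare [J10, AJL].

## 2. Conventions and quoted results

Let $\mathbb R=\omega^\omega$, identified with its finite and countable powers. Fix a Borel map $E:\mathbb R^2\to\mathbb R$ such that every continuous map $\mathbb R\to\mathbb R$ equals $E(e,\cdot)$ for some $e$.

A *measure* is a countably complete ultrafilter, possibly principal. By DC, ultraproducts of ordinals by measures are wellordered, and we identify them with ordinals. For an ordinal $\xi$, $\xi^+$ is the least cardinal above $\xi$. The symbol $\infty$ is larger than every ordinal.

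A pointclass $\Gamma$ containing the clopen sets is *$\Pi^1_1$-like* if it is nonselfdual, has the prewellordering property, and is closed under $\forall^{\mathbb R}$, countable unions and countable intersections. Put $\Delta_\Gamma=\Gamma\cap\check\Gamma$, and let $\delta(\Gamma)$ be the supremum of the lengths of the $\Delta_\Gamma$ prewellorderings. The class $\Delta_\Gamma$ is closed under Borel preimages, and continuous images of its members lie in $\check\Gamma$.

We use Wadge's lemma, Martin's cone measure, and the following standard results.

**Fact 1** ([Mo, 4C, 7D], [J10, §2]). Let $\Gamma$ be $\Pi^1_1$-like and $\delta=\delta(\Gamma)$.

(a) $\delta$ is uncountable and regular, and the $\omega$-club filter on $\delta$ is a normal measure.

(b) $\Delta_\Gamma$ is closed under wellordered unions of length less than $\delta$.

(c) A regular $\Gamma$-norm $\varphi$ on a $\Gamma$-complete set $P$ maps onto $\delta$. For $\eta<\delta$ the set $\{x\in P:\varphi(x)\le\eta\}$ is in $\Delta_\Gamma$. The norm is bounded below $\delta$ on every $\check\Gamma$ subset of $P$.

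**Fact 2** (the classification of Suslin cardinals, due to Kechris, Martin, Steel, Woodin and Jackson; [J10, §3], see also [JSS, §3]).

(a) If $\kappa$ is a Suslin cardinal, then $S(\kappa)$ is nonselfdual, so it has a universal set. It contains a strictly increasing sequence of length $\kappa$.

(b) The Suslin cardinals are closed below their supremum.

(c) If $\lambda$ is a Suslin cardinal of cofinality $\omega$, then the dual class $\check S(\lambda)$ is $\Pi^1_1$-like, $\delta(\check S(\lambda))=\lambda^+$, and $\lambda^+$ is a Suslin cardinal.

(d) A Suslin cardinal $\kappa$ of uncountable cofinality is either $\lambda^+$ for some $\lambda$ as in (c), or a limit of Suslin cardinals. If it is regular, then $\kappa=\delta(\Gamma)$ for a $\Pi^1_1$-like $\Gamma$ with the scale property.

**Fact 3** ([Mo, 2G, 7D]).

(a) *Kunen–Martin theorem.* For infinite $\lambda$, a wellfounded $\lambda$-Suslin relation has rank less than $\lambda^+$.

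(b) *Coding Lemma.* Let $\lambda$ be a Suslin cardinal, and let $\pi:\mathbb R\to\gamma$ be a surjection whose prewellordering is in $S(\lambda)\cap\check S(\lambda)$. Given sets $Z_i\subseteq\mathbb R$ for $i<\gamma$, there is a $\lambda$-Suslin $Z\subseteq\bigcup_iZ_i$ that meets every nonempty $Z_i$. Consequently, every relation on finitely many ordinals coded in this way is in $S(\lambda)\cap\check S(\lambda)$ in the codes.

Two further results, needed only for Theorem C, are quoted in §6.

## 3. The switching game

**Definition 3.1.** A *rank system* consists of a set $J$ of ordinals, a measure $\mu$ on $J$, and, for each $i\in J$, a pointclass $\Delta_i$, an ordinal $\theta_i$ of uncountable cofinality, and a map $r_i:\mathbb R\to\theta_i\cup\{\infty\}$. The following must hold, with $i,j$ ranging over $J$.

**(R1) Definability.** $\Delta_i$ is closed under complements, Borel preimages, and unions indexed by $(J\cap(i+1))\times\omega$. If $j\le i$, then $\Delta_j\subseteq\Delta_i$, and $\{x:r_j(x)\le\eta\}\in\Delta_i$ for every $\eta<\theta_i$.

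**(R2) Boundedness.** If $X$ is the image of a $\Delta_i$ set under a continuous map $\mathbb R\to\mathbb R$, and $r_i<\infty$ on $X$, then $\sup_{x\in X}r_i(x)<\theta_i$.

**(R3) Two closure points.** For every sequence of nondecreasing maps $b_i:\theta_i\to\theta_i$, there are reals $x^e_n$ ($e<2$, $n<\omega$) with $r_i(x^e_n)<\infty$ for all $i,e,n$ such that, putting $g^e(i)=\sup_n r_i(x^e_n)$, we have for almost every $i$:

- (a) $\sup\{r_j(x^e_n):j<i,\ e<2,\ n<\omega\}<g^0(i)<g^1(i)$;
- (b) for each $e$, the sequence $\langle r_i(x^e_n):n<\omega\rangle$ is strictly increasing, and $g^e(i)$ is closed under $b_i$.

A set $B\subseteq\mathbb R$ is a *limit set* of the system if there is a sequence of sets $B^i\in\Delta_i$ such that
$$x\in B\iff x\in B^i\text{ for $\mu$-almost every }i.$$
By DC and countable completeness, the limit sets form a $\sigma$-algebra.

**Theorem 3.2.** *If $B$ is a limit set of a rank system and $\theta=\prod_{i\in J}\theta_i/\mu$, then $h(W(B))\le\theta$.*

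*Proof.* Suppose that $\langle A_\alpha:\alpha<\theta\rangle$ is a sequence of distinct members of $W(B)$. Let $U=E^{-1}[B]$ and $U^i=E^{-1}[B^i]$. Then $U^i\in\Delta_i$, the set $U$ is the limit of the $U^i$, and each $A_\alpha$ is a section $U_z=\{u:(z,u)\in U\}$.

Consider the following game on $\omega$. Player I produces a real coding
$$u,\quad\langle v^0_n:n<\omega\rangle,\quad\langle v^1_n:n<\omega\rangle.$$
Player II produces a real coding $z$ and $\langle y_n:n<\omega\rangle$. Define the *switch* $s:J\to2$ by
$$s(i)=1\iff(z,u)\in U^i.$$
Order the *places* $(i,n)\in J\times\omega$ lexicographically. At the place $(i,n)$,
$$\text{I's score is }r_i\big(v_n^{s(i)}\big),\qquad\text{II's score is }r_i(y_n).$$

If some score is $\infty$, consider the first place where this happens. Player I loses if his score there is $\infty$, and otherwise II loses.

If no score is $\infty$, let $o(i)<\theta_i$ be the supremum of both players' scores at the places $(i,n)$, $n<\omega$. The *outcome* is $[o]_\mu<\theta$, and
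$$\text{II wins}\iff U_z=A_{[o]_\mu}.$$

By AD, one player has a winning strategy. Fix it, and call that player the *winner* and the other the *opponent*. A run according to this strategy is a continuous function of the opponent's real.

*Step 1: bounding the winner's scores.* For $\eta<\theta_i$, let $D(i,n,\eta)$ be the set of reals of the opponent for which all of the opponent's scores at places $\le(i,n)$ are at most $\eta$.

For $j\le i$, the condition $s(j)=1$ is a $\Delta_i$ condition on the opponent's real. So $D(i,n,\eta)\in\Delta_i$ by (R1).

On $D(i,n,\eta)$ the winner's score at $(i,n)$ is not $\infty$. Otherwise the winner would score $\infty$ strictly before the opponent does, and would lose. By (R2), these scores are bounded below $\theta_i$. If the winner is I, we apply (R2) separately to the two $\Delta_i$ pieces on which $s(i)=0$ and $s(i)=1$.

Let $b_i(\eta)$ be the supremum, over all $n$, of the winner's scores at $(i,n)$ on $D(i,n,\eta)$. Since $\operatorname{cf}\theta_i>\omega$, this defines a nondecreasing map $b_i:\theta_i\to\theta_i$. Take $x^e_n$ and $g^e$ from (R3), and put $\alpha_e=[g^e]_\mu$. Then $\alpha_0<\alpha_1<\theta$.

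*Step 2: controlling the outcome.* Consider a run according to the strategy. Suppose that for some $t:J\to2$, the opponent's score at every place $(i,n)$ is $r_i(x_n^{t(i)})$. Let $e$ be the value that $t$ takes almost everywhere. We claim that the outcome is $\alpha_e$.

The opponent never scores $\infty$, so neither does the winner. Take $i$ such that $t(i)=e$ and (R3)(a),(b) hold. For each $n$, the supremum $\eta_n$ of the opponent's scores at places $\le(i,n)$ is less than $g^e(i)$. So the winner's score at $(i,n)$ is at most $b_i(\eta_n)<g^e(i)$. The opponent's scores at the places $(i,n)$ have supremum $g^e(i)$. Hence $o(i)=g^e(i)$, which proves the claim.

*Step 3: I is not the winner.* Let II play $y_n=x^0_n$ and a real $z$ with $U_z=A_{\alpha_0}$. By Step 2 the outcome is $\alpha_0$, so II wins.

*Step 4: II is not the winner.* Since $A_{\alpha_0}\neq A_{\alpha_1}$, there are $d<2$ and $u\in A_{\alpha_d}\setminus A_{\alpha_{1-d}}$. Let I play this $u$ together with
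$$v^0_n=x^d_n,\qquad v^1_n=x^{1-d}_n.$$
Let $z$ be the real produced by II's strategy.

If $u\in U_z$, then $s=1$ almost everywhere, so the outcome is $\alpha_{1-d}$ by Step 2. Then $U_z=A_{\alpha_{1-d}}$, and $u\notin U_z$.

If $u\notin U_z$, then $s=0$ almost everywhere, so the outcome is $\alpha_d$. Then $U_z=A_{\alpha_d}$, and $u\in U_z$.

Both cases are contradictory. ∎

## 4. Proof of Theorem B

Let $\varphi$ be a regular $\Gamma$-norm on a $\Gamma$-complete set $P$. Take $J=\{0\}$ with the principal measure, $\Delta_0=\Delta_\Gamma$ and $\theta_0=\delta(\Gamma)$. Let $r_0=\varphi$ on $P$, and $r_0=\infty$ off $P$.

Fact 1 gives (R1) and (R2). For (R3), choose two ordinals below $\delta(\Gamma)$ that have cofinality $\omega$ and are closed under $b_0$. Then choose sequences in $P$ whose norms strictly increase to them.

The limit sets are exactly the $\Delta_\Gamma$ sets, so Theorem 3.2 gives the first assertion. If $\Gamma'\subsetneq\Delta_\Gamma$, pick $B\in\Delta_\Gamma\setminus\Gamma'$. Wadge's lemma gives $\Gamma'\subseteq W(\mathbb R\setminus B)$, and the second assertion follows. ∎

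## 5. Proof of Theorem A

Fix a Suslin cardinal $\kappa$ of uncountable cofinality. We build a rank system with $\theta\le\kappa^+$ in which every $\kappa$-Suslin set is a limit set.

We often use the fact that the closure points of a nondecreasing map $\kappa\to\kappa$ form a club. This requires only $\operatorname{cf}\kappa>\omega$.

### 5.1 Local ranks

By Fact 2(d) there are two cases.

- *Successor case:* $\kappa=\lambda^+$, where $\lambda$ is a Suslin cardinal of cofinality $\omega$. Let $J=\{\xi:\lambda<\xi<\kappa,\ \operatorname{cf}\xi=\omega\}$.
- *Limit case:* $\kappa$ is a limit of Suslin cardinals. By Fact 2(b), it is a limit of Suslin cardinals of cofinality $\omega$. Let $J$ be the set of $\xi<\kappa$ that have cofinality $\omega$ and are limits of such cardinals.

In both cases $J$ consists of the points of cofinality $\omega$ of a club, and $|\xi|$ is a Suslin cardinal of cofinality $\omega$ for every $\xi\in J$. For $\xi\in J$ put
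$$\Delta_\xi=S(\xi)\cap\check S(\xi),\qquad\theta_\xi=\xi^+\le\kappa.$$
By Facts 1 and 2, $\xi^+$ is regular, $S(\xi)\ne\Delta_\xi$, and $\Delta_\xi$ is closed under unions and intersections of length less than $\xi^+$.

In the limit case, put $\Lambda_\xi=\bigcup_{\gamma<\xi}S(\gamma)$ for $\xi\in J\cup\{\kappa\}$, and $\Lambda=\Lambda_\kappa$. By Wadge's lemma, $\Lambda_\xi$ is closed under complements. It is therefore closed under finite Boolean operations, real quantifiers and Borel preimages. By Facts 2(c) and 1(c), it contains prewellorderings of $\mathbb R$ of every nonzero length below $\xi$.

All trees contain the empty sequence. For a tree $T$ on $\omega\times\kappa$ and $\zeta\le\kappa$, let
$$T(x){\restriction}\zeta=\{t\in\zeta^{<\omega}:(x{\restriction}|t|,t)\in T\}.$$
Let $r^T_\zeta(x)$ be the rank of the root of this tree, or $\infty$ if it is illfounded. Put $p_\zeta[T]=\{x:r^T_\zeta(x)=\infty\}$. Since $\operatorname{cf}\kappa>\omega$, we have $p[T]=\bigcup_{\zeta<\kappa}p_\zeta[T]$.

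If $x\notin p[T]$, then $\zeta\mapsto r^T_\zeta(x)$ is a nondecreasing map from $\kappa$ to $\kappa$. Hence
$$x\notin p[T]\ \Longrightarrow\ \text{for club many }\xi,\quad r^T_\zeta(x)<\xi\ \text{ for all }\zeta<\xi. \tag{1}$$

We also use the following construction. Given a tree $T$ and an analytic $Q\subseteq\mathbb R\times\mathbb R^\omega$, there is a tree $T'$ such that for every infinite $\zeta\le\kappa$,
$$p_\zeta[T']=\{x:\exists\vec w\ [(x,\vec w)\in Q\ \wedge\ \forall n\ w_n\in p_\zeta[T]]\}. \tag{2}$$
A branch of $T'(x)$ interleaves the digits of $\vec w$, an integer witness to $(x,\vec w)\in Q$, and branches through all the $T(w_n)$.

**Lemma 5.1.** *Let $T$ be a tree on $\omega\times\kappa$, and let $\xi\in J$.*

(a) *If $\zeta\le\xi$ and $\eta<\xi^+$, then $\{x:r^T_\zeta(x)\le\eta\}\in\Delta_\xi$.*

(b) *If $X\in S(\xi)$ and $r^T_\xi<\infty$ on $X$, then $r_\xi^T$ is bounded below $\xi^+$ on $X$.*

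*Proof.* (a) For $t\in\zeta^{<\omega}$, let $D_{t,\eta}$ be the set of $x$ such that either $t\notin T(x){\restriction}\zeta$, or $t$ has rank less than $\eta$ in that tree. The set $D_{t,0}$ is clopen, and
$$D_{t,\eta}=D_{t,0}\cup\bigcup_{\eta'<\eta}\ \bigcap_{\alpha<\zeta}D_{t^\frown\alpha,\eta'}.$$
By induction on $\eta<\xi^+$, all these sets are in $\Delta_\xi$.

(b) Write $X=p[Q]$ with $Q$ a tree on $\omega\times\xi$. Consider the tree of triples $(s,t,t')$ with $(s,t)\in Q$, $(s,t')\in T$ and $t'\in\xi^{<\omega}$. It is wellfounded and has size at most $|\xi|$, so its rank is less than $\xi^+$. For each $x\in X$, the tree $T(x){\restriction}\xi$ embeds into it. ∎

### 5.2 The measure

**Lemma 5.2.** *There is a measure $\mu$ on $\kappa$ that contains $J$ and every club, and satisfies $[\mathrm{id}]_\mu\le\kappa$. If $\kappa$ is singular, then $\mu$ concentrates on a set of order type $\operatorname{cf}\kappa$.*

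*Proof.* If $\kappa$ is regular, take the $\omega$-club measure given by Facts 2(d) and 1(a).

Suppose that $\rho=\operatorname{cf}\kappa<\kappa$. We are then in the limit case. Fix a surjection $\pi:\mathbb R\to\rho$ with prewellordering in $\Lambda$, and put $\sigma_x=\{\pi(w):w\le_Tx\}$. Let $\mathcal H$ be the set of Turing invariant maps $H:\mathbb R\to\rho$ such that

- $\{(x,w):H(x)=\pi(w)\}\in\Lambda$, and
- for each $i<\rho$, we have $H(x)>i$ on a cone.

The map $x\mapsto\sup\sigma_x$ belongs to $\mathcal H$. By DC, choose $H\in\mathcal H$ minimal modulo the cone measure. Let $\nu$ be the image of the cone measure under $H$. It contains every tail of $\rho$.

Let $g:\rho\to\rho$ satisfy $g(i)<i$ for $\nu$-almost every $i$. By the Coding Lemma, $g\circ H$ satisfies the first condition above. By minimality it fails the second. So $g$ is bounded below $\rho$ on a set in $\nu$.

It follows that $\nu$ contains every club $C\subseteq\rho$. Otherwise $g(i)=\sup(C\cap i)$ would be regressive almost everywhere and unbounded on every set in $\nu$.

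The map $H'(x)=\sup(\sigma_x\cap H(x))$ belongs to $\mathcal H$, and $H'\le H$. So $H'=H$ on a cone. Hence $\nu$ concentrates on ordinals of cofinality $\omega$.

Let $c:\rho\to\kappa$ be increasing, continuous and cofinal, and let $\mu$ be the image of $\nu$ under $c$. Then $\mu$ contains $\operatorname{ran}c$, every club, and $J$. By continuity of $c$, every function that is regressive $\mu$-almost everywhere is bounded below $\kappa$ almost everywhere. It therefore suffices to show that the ultrapower ${}^\rho\gamma/\nu$ has order type less than $\kappa$ for each nonzero $\gamma<\kappa$.

Fix a surjection $\pi':\mathbb R\to\gamma$ with prewellordering in $\Lambda$. Take a sufficiently large Suslin cardinal $\lambda'<\kappa$ and a set $V\in S(\lambda')$ universal for the $\lambda'$-Suslin subsets of $\mathbb R^2$. Say that $e$ codes $f_e:\rho\to\gamma$ if
$$V_e=\{(w,v):f_e(\pi(w))=\pi'(v)\}.$$
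By the Coding Lemma, every function from $\rho$ to $\gamma$ has a code. The relation

> $e$ and $e'$ are codes, and $f_e(H(x))<f_{e'}(H(x))$ on a cone of $x$

is built from finitely many sets in $\Lambda$ by Boolean operations and real quantifiers. So it lies in $\Lambda$. It is wellfounded, and its rank is the order type of ${}^\rho\gamma/\nu$. By the Kunen–Martin theorem, this is less than $\kappa$. ∎

Fix such a $\mu$ and regard it as a measure on $J$.

### 5.3 Dominating functions by local ranks

We fix a tree $T_0$ on $\omega\times\kappa$ as follows.

- If $\kappa$ is singular, let $T_0$ be any tree with $p[T_0]\notin\Lambda$.
- If $\kappa$ is regular, take $\Gamma$ as in Fact 2(d), a $\Gamma$-complete set $P$, and a $\Gamma$-scale $\langle\varphi_n\rangle$ of regular norms on $P$. Let $T_0$ be the tree of the scale, so that $p[T_0]=P$.

In the regular case, Fact 1(c) applied to each norm shows that
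$$\text{every $\check\Gamma$ subset of $P$ is contained in $p_\zeta[T_0]$ for some }\zeta<\kappa. \tag{3}$$

**Lemma 5.3.** *There is a tree $T_1$ on $\omega\times\kappa$ such that, for almost every $\xi$, the set $\{r_\xi^{T_1}(z):z\notin p[T_1]\}$ is unbounded in $\xi^+$.*

*Proof.* Say that a tree $T$ *captures $B$ at $\zeta$* if some continuous map sends $B$ into $p_\zeta[T]$ and sends $\mathbb R\setminus B$ into $\mathbb R\setminus p[T]$. This property persists to larger $\zeta$ and passes to continuous preimages of $B$.

Suppose that $g$ witnesses that $T$ captures $B$ at $\xi\in J$, and that $r_\xi^T(z)\le\eta<\xi^+$ for all $z\notin p[T]$. Then
$$\mathbb R\setminus B=g^{-1}\{z:r_\xi^T(z)\le\eta\},$$
so $B\in\Delta_\xi$ by Lemma 5.1(a). Since $S(\xi)\ne\Delta_\xi$, it suffices to find $T_1$ which, for almost every $\xi$, captures every $\xi$-Suslin set at $\xi$.

In the successor case, take a tree on $\omega\times\lambda$ that projects to an $S(\lambda)$-complete set. Assume now that we are in the limit case.

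*Claim.* $T_0$ captures each $B\in\Lambda$ at some $\zeta<\kappa$.

Suppose first that $\kappa$ is regular. If some $\gamma$-Suslin set with $\gamma<\kappa$ were outside $\Delta_\Gamma$, then Wadge's lemma would give $\Delta_\Gamma\subseteq S(\gamma)$. The Kunen–Martin theorem would then give $\kappa\le\gamma^+$, which is false. So $B\in\Delta_\Gamma$. Take a continuous $g$ with $B=g^{-1}[P]$, and apply (3) to $g[B]$.

Suppose next that $\kappa$ is singular and that the claim fails for $B$. Let $\langle\zeta_i:i<\operatorname{cf}\kappa\rangle$ be cofinal in $\kappa$. For each $i$, consider the game in which I plays $a$, II plays $y$, and II wins iff
$$(a\in B\wedge y\in p_{\zeta_i}[T_0])\ \vee\ (a\notin B\wedge y\notin p[T_0]).$$
A winning strategy for II would capture $B$ at $\zeta_i$. So I has a winning strategy, which shows that
$$Z_i=\big\{e:\ p_{\zeta_i}[T_0]\subseteq\{y:E(e,y)\notin B\}\subseteq p[T_0]\big\}$$
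is nonempty. Since $\operatorname{cf}\kappa<\kappa$, the Coding Lemma gives $Z\in\Lambda$ contained in $\bigcup_i Z_i$ and meeting every $Z_i$. Then
$$p[T_0]=\{y:\exists e\in Z\ E(e,y)\notin B\}\in\Lambda,$$
contrary to the choice of $T_0$. This proves the claim.

For each $\gamma<\kappa$, all $\gamma$-Suslin sets reduce to a single member of $\Lambda$. So there is a least $\zeta(\gamma)<\kappa$ at which $T_0$ captures all of them. The map $\gamma\mapsto\zeta(\gamma)$ is nondecreasing. Hence, for almost every $\xi$, the tree $T_0$ captures every member of $\Lambda_\xi$ at $\xi$.

By (2), there is a tree $T_1$ such that for all infinite $\zeta\le\kappa$,
$$p_\zeta[T_1]=\{\langle\vec e,a\rangle:\exists v\ \forall n\ E(e_n,\langle a,v\rangle)\in p_\zeta[T_0]\}.$$
Fix $\xi\in J$ at which $T_0$ captures all of $\Lambda_\xi$. Then $T_1$ captures at $\xi$ every set of the form
$$\{a:\exists v\ \forall n\ \langle a,v\rangle\in B_n\},\qquad B_n\in\Lambda_\xi. \tag{4}$$
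Indeed, choose $e_n$ so that $E(e_n,\cdot)$ witnesses the capture of $B_n$, and use the map $a\mapsto\langle\vec e,a\rangle$.

It remains to put $p[Q]$ in the form (4) for every tree $Q$ on $\omega\times\xi$. Choose nonzero $\xi_k<\xi$ with $\sup_k\xi_k=\xi$, and surjections $\pi_k:\mathbb R\to\xi_k$ with prewellorderings in $\Lambda_\xi$. View $v$ as coding a sequence of pairs $(k_n,w_n)\in\omega\times\mathbb R$. For $m<\omega$ and $q\in\omega^m$, let $B_q$ consist of the $\langle a,v\rangle$ such that
$$\langle k_n:n<m\rangle=q\ \Longrightarrow\ \big(a{\restriction}m,\langle\pi_{k_n}(w_n):n<m\rangle\big)\in Q.$$
Each $B_q$ involves only finitely many of the $\pi_k$, so $B_q\in\Lambda_\xi$ by the Coding Lemma. Finally, $a\in p[Q]$ iff $\exists v\,\forall q\ \langle a,v\rangle\in B_q$. ∎

**Lemma 5.4.** *There is a tree $R$ on $\omega\times\omega\times\kappa$ with the following property. Let $J'\subseteq J$ have measure one, and let $\langle Z_\xi:\xi\in J'\rangle$ be nonempty sets of reals. Then there is a real $x$ such that*

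(a) *$(x,z)\in p[R]$ implies $z\in\bigcup_\xi Z_\xi$;*

(b) *for almost every $\xi$, there is $z\in Z_\xi$ with $(x,z)\in p_\xi[R]$.*

*Proof.* Suppose first that $\kappa$ is singular. Fix $K\in\mu$ of order type $\operatorname{cf}\kappa$. Take a Suslin cardinal $\lambda'<\kappa$ such that $S(\lambda')\cap\check S(\lambda')$ contains a prewellordering of $\mathbb R$ of that length. Let $R$ be a tree on $\omega\times\omega\times\lambda'$ projecting to a universal $\lambda'$-Suslin set. By the Coding Lemma, some section of $p[R]$ is contained in $\bigcup_\xi Z_\xi$ and meets $Z_\xi$ for every $\xi\in K\cap J'$. This suffices, since $p_\xi[R]=p[R]$ for $\xi\ge\lambda'$.

Suppose now that $\kappa$ is regular. By (2), take $R$ such that for all infinite $\zeta\le\kappa$,
$$p_\zeta[R]=\{(x,z):\exists\vec w\ [z=E(x,\vec w)\wedge\forall n\ w_n\in p_\zeta[T_0]]\}.$$

Given $\langle Z_\xi\rangle$, consider the game in which I plays $\vec w\in\mathbb R^\omega$, and II plays $\vec w'\in\mathbb R^\omega$ and $z$. If there is a least $n$ such that $w_n\notin P$ or $w'_n\notin P$, then II wins iff $w_n\notin P$. Otherwise the outcome is
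$$\xi=\sup_n\max(\varphi_0(w_n),\varphi_0(w'_n)),$$
and II wins iff $\xi\in J'$ and $z\in Z_\xi$.

Fix a winning strategy for one of the players. Consider the plays of the opponent whose entries $0,\dots,n$ lie in $P$ and have $\varphi_0$-norm at most $\eta$. They form a $\Delta_\Gamma$ set, so the winner's $n$th entries against them form a $\check\Gamma$ subset of $P$. Hence there is a nondecreasing $b:\kappa\to\kappa$ such that $b(\eta)$ bounds the $\varphi_0$-norms of these entries for all $n$. By (3), we may also arrange that
$$\{w\in P:\varphi_0(w)\le\eta\}\subseteq p_{b(\eta)}[T_0].$$

Almost every $\xi\in J'$ is closed under $b$. For such a $\xi$, take a sequence in $P$ whose $\varphi_0$-norms strictly increase to $\xi$. Its entries lie in $p_\xi[T_0]$. If the opponent plays this sequence, the outcome is $\xi$.

The winner cannot be I, since II could play this sequence together with some $z\in Z_\xi$. So the winner is II. Choose $x$ such that $E(x,\vec w)$ is the real $z$ that her strategy produces against $\vec w$. Then (a) holds because she wins against every $\vec w\in P^\omega$, and (b) holds by the preceding paragraph. ∎

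**Lemma 5.5.** *There is a tree $T$ on $\omega\times\kappa$ such that for every $f\in\prod_{\xi\in J}\xi^+$, there is $x\notin p[T]$ with $r^T_\xi(x)>f(\xi)$ almost everywhere. Moreover,*
$$\prod_{\xi\in J}\xi^+/\mu\le\kappa^+.$$

*Proof.* Let $T(x)$ consist of the initial segments of the interleavings $(s_0,t_0,t'_0,s_1,t_1,t'_1,\dots)$ of those triples $(s,t,t')$ that satisfy
$$(x{\restriction}|s|,s,t)\in R\quad\text{and}\quad(s,t')\in T_1.$$
Given $f$, let
$$Z_\xi=\{z\notin p[T_1]:r_\xi^{T_1}(z)>f(\xi)\}.$$
By Lemma 5.3, almost every $Z_\xi$ is nonempty. Take $x$ from Lemma 5.4.

A branch through $T(x)$ would give $z\in p[T_1]$ with $(x,z)\in p[R]$, contrary to Lemma 5.4(a). So $x\notin p[T]$.

For almost every $\xi$, there are $z\in Z_\xi$ and $g\in\xi^\omega$ with $(x,z,g)\in[R]$. Interleaving with $z$ and $g$ embeds $T_1(z){\restriction}\xi$ into $T(x){\restriction}\xi$. Hence $r^T_\xi(x)>f(\xi)$.

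For the last assertion, keep $f$ and $x$, and fix a wellordering of $\kappa^{<\omega}$. Suppose that $f'<f$ almost everywhere. For almost every $\xi$, the wellfounded tree $T(x){\restriction}\xi$ has a node of rank exactly $f'(\xi)$. Let $t_{f'}(\xi)$ be the first such node. The map $[f']_\mu\mapsto[t_{f'}]_\mu$ is well defined and injective.

By countable completeness, $t_{f'}(\xi)$ has constant length almost everywhere. Each of its coordinates represents an ordinal below $[\mathrm{id}]_\mu\le\kappa$. So $[f]_\mu$ injects into $\kappa^{<\omega}$, and $[f]_\mu<\kappa^+$. ∎

### 5.4 Completing the proof

Let $T$ be the tree of Lemma 5.5, and put $r_\xi=r^T_\xi$. We check that $J,\mu,\langle\Delta_\xi,\xi^+,r_\xi\rangle$ is a rank system. Conditions (R1) and (R2) follow from Lemma 5.1 and the closure properties of $\Delta_\xi$.

For (R3), let nondecreasing maps $b_\xi:\xi^+\to\xi^+$ be given. By DC and Lemma 5.5, choose reals $x_\beta\notin p[T]$ for $\beta<\omega+\omega$ so that, almost everywhere,
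$$r_\xi(x_\beta)>\sup\Big(\{\xi\}\cup\{r_\xi(x_{\beta'}),\ b_\xi(r_\xi(x_{\beta'})):\beta'<\beta\}\Big).$$
The right side is less than $\xi^+$ because $\xi^+$ is regular. Put $x^0_n=x_n$ and $x^1_n=x_{\omega+n}$. Then (R3)(b) holds almost everywhere, and so does $\xi<g^0(\xi)<g^1(\xi)$. By (1) and countable completeness, for almost every $\xi$ we have $r_\zeta(x_\beta)<\xi$ for all $\zeta<\xi$ and all $\beta$. This gives (R3)(a).

Theorem 3.2 and Lemma 5.5 now yield
$$h(W(B))\le\kappa^+\quad\text{for every limit set }B. \tag{5}$$

**Every $\kappa$-Suslin set is a limit set.** Let $B=p[Q]$ with $Q$ a tree on $\omega\times\kappa$, and put
$$B^\xi=\bigcup_{\zeta<\xi}\{x:r^Q_\zeta(x)>\xi\}.$$
By Lemma 5.1(a), $B^\xi\in\Delta_\xi$. If $x\in B$, then $r^Q_\zeta(x)=\infty$ for some $\zeta<\kappa$, so $x\in B^\xi$ for all $\xi>\zeta$. If $x\notin B$, then $x\notin B^\xi$ for almost every $\xi$, by (1).

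So (5) applies throughout the $\sigma$-algebra generated by $S(\kappa)$. Applying it to an $S(\kappa)$-complete set gives $h(S(\kappa))\le\kappa^+$. Equality follows from Fact 2(a).

**Sets with $\infty$-Borel codes.** Suppose that $\kappa$ is regular. A code on $\kappa$ is a wellfounded tree $C\subseteq\kappa^{<\omega}$ together with open sets $O_t$ for $t\in C$. It codes $B_\emptyset$, where
$$B_t=O_t\cup\bigcup_{t^\frown\alpha\in C}(\mathbb R\setminus B_{t^\frown\alpha}).$$
Define $B_t^\xi$ in the same way from $C\cap\xi^{<\omega}$. By induction, $B_t^\xi\in\Delta_\xi$.

Fix $x$. Let $w(t)$ be the least $\alpha$ with $t^\frown\alpha\in C$ and $x\notin B_{t^\frown\alpha}$, if there is one. Club many $\xi$ are closed under $w$. For these $\xi$, induction shows that $x\in B_t\iff x\in B_t^\xi$ for all $t\in C\cap\xi^{<\omega}$. So $B_\emptyset$ is a limit set, and (5) applies.

**Countable cofinality.** Let $\lambda$ be a Suslin cardinal of cofinality $\omega$. Then $\lambda^+$ is a regular Suslin cardinal, so
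$$h(S(\lambda))\le h(S(\lambda^+))=\lambda^{++}.$$
By Facts 2(c) and 1(c), the initial segments of a regular $\check S(\lambda)$-norm on a complete set form a $\lambda^+$-sequence of distinct members of $S(\lambda)$. Hence $h(S(\lambda))=\lambda^{++}$. This completes the proof of Theorem A. ∎

### 5.5 Sargsyan's conjecture under $\mathrm{AD}^+$

**Corollary 5.6** (ZF + AD + $\mathrm{DC}_{\mathbb R}$). *If $\kappa$ is a Suslin cardinal of uncountable cofinality, then there is no $\kappa^+$-sequence of distinct $\kappa$-Suslin sets.*

*Proof.* Suppose there is one. We have $\kappa<\Theta$, so $\kappa^+<\Theta$ by the Coding Lemma. Let $Y\subseteq\mathbb R$ code a prewellordering of length $\kappa^+$ and the sequence relative to it. Then $L(Y,\mathbb R)$ satisfies ZF + AD + DC and contains the sequence.

By the Coding Lemma, this model contains every subset of $\kappa$. So it computes $\operatorname{cf}\kappa$, $\kappa^+$, and $S(\gamma)$ for all $\gamma\le\kappa$ correctly. This contradicts Theorem A in $L(Y,\mathbb R)$. ∎

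## 6. Proof of Theorem C

Let $\delta=\delta^1_3$. We use two results from Jackson's analysis of the projective ordinals.

**Fact 4** (Jackson's coding for the strong partition property of $\delta$, in Martin's framework; [J99], see also [J10]). There are maps $r_i:\mathbb R\to\delta\cup\{\infty\}$, for $i<\delta$, with these properties:

- every $f:\delta\to\delta$ equals $i\mapsto r_i(x)$ for some real $x$;
- $\{x:r_i(x)=\eta\}\in\Delta^1_3$ for all $i,\eta<\delta$;
- $r_i$ is bounded below $\delta$ on every $\Sigma^1_3$ set on which it omits the value $\infty$.

**Fact 5** ([J99], [JK]; see also [JL]). We have $\delta^1_5=\aleph_{\omega^{\omega^\omega}+1}$ and $\delta^1_6=(\delta^1_5)^+$. Every successor cardinal strictly between $\delta$ and $\delta^1_5$ is the ultrapower ${}^\delta\delta/\mu$ for some measure $\mu$ on $\delta$.

Let $\mu$ be any measure on $\delta$. Put $J=\delta$, $\Delta_i=\Delta^1_3$ and $\theta_i=\delta$, and use the maps of Fact 4. Conditions (R1) and (R2) follow from Facts 1(b) and 4.

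For (R3), define $F:\delta\times(\omega+\omega)\to\delta$ by recursion in the lexicographic order. Let $F(i,\beta)$ be the least ordinal above all earlier values of $F$ and above $b_i(F(i,\beta'))$ for all $\beta'<\beta$. This is less than $\delta$ because $\delta$ is regular. Choose $x^e_n$ with $r_i(x^e_n)=F(i,\omega\cdot e+n)$ for all $i$. Then (R3)(a),(b) hold for every $i$, so we have a rank system.

Now let $\lambda$ be as in Theorem C. By Fact 5, the limit cardinals in the given interval have cofinality $\omega$. So $\lambda=\kappa^+$ for some cardinal $\kappa$.

Suppose that $\lambda<\delta^1_5$. Choose $\mu$ with ${}^\delta\delta/\mu=\lambda$, and $f:\delta\to\delta$ with $[f]_\mu=\kappa$. By Fact 1(b), the sets
$$B^i=\{(x,y):r_i(x)=r_i(y)<f(i)\}$$
are $\Delta^1_3$. Let $B$ be their limit. By Theorem 3.2, $h(W(B))\le\lambda$.

For $\alpha<\kappa$, let $A_\alpha$ be the set of $y$ such that $i\mapsto r_i(y)$ agrees almost everywhere with a function representing $\alpha$. These sets are pairwise disjoint, and they are nonempty by Fact 4. For any $x\in A_\alpha$, the section $B_x$ equals $A_\alpha$. Thus $h(W(B))>\kappa$, and so $h(W(B))=\lambda$.

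If $\lambda=\delta^1_5$, let $B$ be a $\Delta^1_5$ prewellordering of length $\kappa$. Its sections give $h(W(B))>\kappa$, and Theorem B gives $h(W(B))\le\lambda$.

If $\lambda=\delta^1_6$, apply Theorem A to $S(\delta^1_5)=\Sigma^1_6$. ∎
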